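# Infinitely many solutions for critical problems with jumping nonlinearities in dimensions $4s\le N<6s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s\le 1$ and $4s\le N<6s$. We prove that the Dirichlet problem for $(-\Delta)^su=bu^+-au^-+|u|^{2^*_s-2}u$ on any bounded Lipschitz domain has infinitely many sign-changing solutions whenever $a,b>0$ and $\max\{a,b\}>\lambda_1$. No condition involving the Dancer–Fučík spectrum is needed. In particular, the classical Brezis–Nirenberg problem in dimensions 4 and 5 has infinitely many solutions for every $\lambda>\lambda_1$, without any symmetry of the domain.

## 1. Introduction

Let $0<s\le1$, $N>2s$ and $p=2N/(N-2s)$. Let $\Omega\subset\mathbb R^N$ be a bounded open set with Lipschitz boundary, connected if $s=1$. For $a,b>0$ consider
$$(-\Delta)^su=bu^+-au^-+|u|^{p-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^N\setminus\Omega. \tag{P}$$
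The normalization of $(-\Delta)^s$ plays no role. Solutions are the critical points of
$$E(u)=\tfrac12\|u\|^2-\int G(u)-\tfrac1p\int|u|^p,\qquad G(u)=\tfrac a2u^2+\tfrac{b-a}2(u^+)^2,$$
on $H=\{u\in H^s(\mathbb R^N):u=0\text{ off }\Omega\}$, where $\|u\|^2=\int u(-\Delta)^su$. Let $\lambda_1<\lambda_2<\cdots$ be the distinct Dirichlet eigenvalues. Let $c^*=\frac sNS^{N/2s}$, where $S$ is the Sobolev constant.

### Previous results

In the square $Q_l=(\lambda_{l-1},\lambda_{l+1})^2$, $l\ge2$, the Dancer–Fučík spectrum has a minimal curve $b=\nu_{l-1}(a)$ and a maximal curve $b=\mu_l(a)$. For $s<1$, and $\Omega$ also satisfying an exterior ball condition, Molica Bisci, Perera, Servadei and Sportelli [16] found one nontrivial solution for $(a,b)\in Q_l$ in two cases:

* $b\ge\mu_l(a)$ and $N>2(1+\sqrt2)s$ (their Theorem 1.1);
* $b<\nu_{l-1}(a)$ and $N\ge4s$ (their Theorem 1.2).

The same statements for $s=1$ are due to Perera and Sportelli [18]. Dipierro, Perera, Sportelli and Valdinoci [10] treat more general operators in part of the region $b<\nu_{l-1}(a)$. These theorems do not cover the region between the curves or the points outside the squares.

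More is known when $a=b=\lambda$, so that $E$ is even. For existence when $s<1$ see [19, 20]. For $s=1$ the situation is as follows.

* Existence for $N\ge4$ goes back to [3, 4]. The remaining case, $N=4$ with $\lambda$ an arbitrary eigenvalue, is treated for smooth domains in a 2026 preprint of He, Liu, Wei and Wu [12].
* There are infinitely many solutions if $N\ge7$ (Devillanova and Solimini [9]), and in lower dimensions on certain symmetric domains [11, 21].
* On general domains with $N=4,5$, the multiplicity results I know of give finitely many solutions for a fixed $\lambda$; see [6, 7] and the survey in [12].

### New results

**Theorem 1.** *Let $4s\le N<6s$, $a,b>0$ and $\max\{a,b\}>\lambda_1$. For every sufficiently large integer $k$, problem (P) has a bounded sign-changing solution $u_k$, and*
$$E(u_k)=kc^*+o(1)\qquad(k\to\infty).$$
*In particular, (P) has infinitely many solutions.*

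**Corollary 2.**

1. *If $4s\le N<6s$, then (P) has a nontrivial solution for every $(a,b)\in(0,\infty)^2\setminus\{(\lambda_1,\lambda_1)\}$.*
2. *Theorem 1.1 of [16], and its counterpart for $s=1$ in [18], hold for all $N\ge4s$.*
3. *If $N\in\{4,5\}$ and $\lambda>\lambda_1$, then $-\Delta u=\lambda u+|u|^{4/(N-2)}u$ has infinitely many solutions in $H_0^1(\Omega)$, on every bounded Lipschitz domain.*

*Proof.* In (1), if Theorem 1 does not apply, then $\lambda=\min\{a,b\}<\lambda_1$. By [3, 20] the infimum of $(\|u\|^2-\lambda\int u^2)/\|u\|_p^2$ lies in $(0,S)$. It is therefore attained by a nonnegative function, and a suitable positive or negative multiple of that function solves (P). Statement (2) follows because $2(1+\sqrt2)<6$ and $a,b>\lambda_1$ in $Q_l$. Statement (3) is a special case of Theorem 1. ∎

Nothing new is claimed for $N\ge6s$, or about multiplicity when $\max\{a,b\}\le\lambda_1$.

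### Method

Suppose $b>\lambda_1$. The solutions consist of $k$ negative bubbles in a small positive background $tw$. The function $w$ solves an obstacle problem, and the bubbles fill its contact set. Because the background has one sign, the Dancer–Fučík spectrum never enters. We let the bubble sizes respond to the background in a way that makes the leading-order energy convex in the background. We then maximize over all configurations of bubbles.

Several ingredients come from earlier work. Using the number of bubbles as the large parameter in a Lyapunov–Schmidt reduction is an idea of Wei and Yan [22]. Max–min schemes with many bumps, and comparisons in which one bump is added or removed, appear in [1, 5, 17]. The balance between a fixed number of bubbles and a small eigenfunction, for $N=4,5$ and $\lambda$ near an eigenvalue, appears in [13, 15].

## 2. Preliminaries and the limit profile

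From now on $4s\le N<6s$. Replacing $u$ by $-u$ exchanges $a$ and $b$, so we assume $b>\lambda_1$. Put
$$m=\tfrac{N-2s}2\in[s,2s),\qquad \beta=p-2=\tfrac{2s}m\in(1,2].$$
Let $X=H\cap L^\infty$, with $\|\cdot\|_X=\|\cdot\|+\|\cdot\|_\infty$. The function $G$ is convex. Since $p>3$, the embedding $H\subset L^3$ is compact.

**The Green function.** We use the following standard facts of potential theory (see [14]). Let $\Gamma_0(x)=c_0|x|^{-2m}$ be the fundamental solution, and let $\Gamma$ be the Green operator of $\Omega$. There are probability measures $\pi_x$ on $\mathbb R^N\setminus\Omega$ such that
$$\Gamma F(x)=\Gamma_0*F(x)-\int\Gamma_0*F\,d\pi_x\qquad(x\in\Omega) \tag{1}$$
whenever $F$ and $\Gamma_0*|F|$ are bounded. The Green function
$$\Gamma(x,x')=\Gamma_0(x-x')-\gamma(x,x'),\qquad\gamma(x,x')=\int\Gamma_0(z-x')\,d\pi_x(z),$$
is symmetric and positive. The function $\gamma$ is locally Lipschitz, and it is bounded when one variable stays in a compact subset of $\Omega$.

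Since $3m<N$, the map $x\mapsto\Gamma(x,\cdot)$ is continuous from $\overline\Omega$ to $L^{3/2}$, and it vanishes on $\partial\Omega$. Hence $\Gamma:L^3\to H\cap C_0(\Omega)$ is compact. For the same reason, weak convergence of measures implies $L^{3/2}$ convergence of their Green potentials.

Splitting the integral at $|z-x'|=|x-x'|/2$ gives
$$\int_\Omega|z-x|^{-\alpha}|z-x'|^{-2m}dz\le C|x-x'|^{-2m}\qquad(0\le\alpha<N,\ x,x'\in\Omega). \tag{2}$$
Set $\Gamma_2(x,x')=\int\Gamma(x,z)\Gamma(z,x')\,dz$ and $\Lambda=\Gamma+a\Gamma_2$. The kernels $\Gamma,\Gamma_2,\Lambda$ are nonnegative, lower semicontinuous, continuous off the diagonal, and at most $C\Gamma_0$.

**Bubbles.** For $q>0$ and $x_0\in\mathbb R^N$ let
$$U(x)=c_0q\,(\varepsilon^2+|x-x_0|^2)^{-m},$$
where $\varepsilon=\mathrm{const}\cdot q^{1/m}$ is chosen so that $U=\Gamma_0*U^{p-1}$. Then $\int U^{p-1}=q$ and $(\frac12-\frac1p)\int U^p=c^*$. Put
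$$D_0=q\,\partial_q,\quad D_l=\varepsilon\,\partial/\partial x_{0,l}\ \ (1\le l\le N),\quad Z_l=D_lU,\quad Y_l=(p-1)U^\beta Z_l .$$
We have $|Z_l|\le CU$, $\Gamma_0*Y_l=Z_l$, and $\int Y_lZ_{l'}=n_l\delta_{ll'}$ with constants $n_l>0$.

We use the nondegeneracy theorem ([2] for $s=1$, [8] for $s<1$): *every bounded solution $\psi\in\dot H^s(\mathbb R^N)$ of $(-\Delta)^s\psi=(p-1)U^\beta\psi$ is a linear combination of $Z_0,\dots,Z_N$.*

**Lemma 3.** *There are $w\in H\cap C_0(\Omega)$ and $0\le\sigma\in L^\infty(\Omega)$, $\sigma\not\equiv0$, such that*
$$(-\Delta)^sw=bw-\sigma,\qquad 0<w\le1\text{ in }\Omega,\qquad\sigma=0\text{ a.e. on }\{w<1\}.$$

*Proof.* The functional $\frac12\|v\|^2-\frac b2\int v^2+\frac b{j+2}\int|v|^{j+2}$ does not increase when $v$ is replaced by $\min\{|v|,1\}$. So it has a minimizer with $0\le w_j\le1$. Testing with the first eigenfunction shows that the minimum is at most $-c<0$ for large $j$. Thus $\int w_j^2$ is bounded away from zero.

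We have $w_j=\Gamma(bw_j-\sigma_j)$, where $\sigma_j=bw_j^{j+1}\in[0,bw_j]$. Along a subsequence, $w_j\to w\ne0$ uniformly and in $H$, and $\sigma_j\to\sigma$ weakly-$*$ in $L^\infty$. Clearly $\sigma=0$ on $\{w<1\}$. Since $bw-\sigma\ge0$, we get $w>0$. Finally $\sigma\not\equiv0$, because $b>\lambda_1$ admits no positive eigenfunction. ∎

Define
$$\kappa=\int\sigma,\qquad K=\{w\ge\tfrac12\},\qquad\varphi_0=w+\Gamma\sigma=b\Gamma w,$$
$$\Theta=w+\Lambda\sigma=a\Gamma\varphi_0+(b-a)\Gamma w. \tag{3}$$
Let $H_0=H$ if $N>4s$. If $N=4s$, let $H_0$ be the orthogonal complement of $\varphi_0$ in $H$. On $H\times L^2$ consider the bounded quadratic form
$$\mathcal Q(\psi,h)=\|\psi\|^2-\|\Gamma(h\sigma)\|^2-b\int(\psi-\Gamma(h\sigma))^2-(\beta-1)\int h^2\sigma .$$

**Lemma 4.** *There is a finite rank operator $T\psi=\sum_{\alpha\ge1}\langle\psi,\zeta_\alpha\rangle g_\alpha$, with $\zeta_\alpha,g_\alpha\in C_c^\infty(\Omega)$, such that $\mathcal Q(\psi,T\psi)\ge c\|\psi\|^2$ on $H_0$ for some $c>0$.*

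*Proof.* Since $\sigma w=\sigma$, the function $w$ is a positive eigenfunction of $(-\Delta)^s+\sigma$ with eigenvalue $b$. Hence $Q(v)=\|v\|^2+\int(\sigma-b)v^2$ is nonnegative and vanishes only on $\mathbb Rw$.

The map $\mathcal Sv=v+\Gamma(\sigma v)$ is an isomorphism of $H$ with $\mathcal Sw=\varphi_0$, and
$$\mathcal Q(\mathcal Sv,v)=Q(v)+(2-\beta)\int\sigma v^2 .$$
This form is positive on $\mathcal S^{-1}H_0\setminus\{0\}$ and is a compact perturbation of $\|v\|^2$. So it is coercive on $\mathcal S^{-1}H_0$. It remains to approximate the compact operator $\mathcal S^{-1}:H\to L^2$ in norm by an operator $T$ of the stated form. ∎

## 3. Configurations and their energy

A *configuration* is $\xi=(y_i,x_i)_{i=1}^k$ with $y_i\ge0$ and $x_i\in K$. The index $i$ is *active* if $y_i>0$. Sums run over active indices unless the range $1\le i\le k$ is displayed. Put
$$\rho_i=\frac{\kappa y_i}k,\quad\rho=\sum\rho_i\delta_{x_i},\quad d_{ij}=|x_i-x_j|,\quad P_i(x)=\sum_{j\ne i}\rho_j\Gamma_0(x-x_j).$$

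For large $k$ there is a *reference configuration* $\xi^0$ with all $y_i=1$, with $d_{ij}\ge ck^{-1/N}$, and with $\rho\rightharpoonup\sigma$ as $k\to\infty$. To build it, partition $\mathbb R^N$ into cubes of side $k^{-1/(2N)}$. In each cube meeting $\operatorname{supp}\sigma$, choose a number of points within $1$ of $k/\kappa$ times its $\sigma$-mass, with $k$ points in all. Since $\sigma$ is bounded, they can be taken from a lattice of mesh $ck^{-1/N}$. Comparison with an integral gives
$$\sum_{j\ne i,\ d_{ij}<r}\rho_j\Gamma_0(x_i-x_j)\le Cr^{2s}\qquad\text{for }\xi^0. \tag{4}$$

Fix $M\ge2+\max_K\Theta+4\kappa\max_{K\times K}\gamma$ so large that $P_i(x_i)\le M$ for $\xi^0$. For $n=2,4$ define the compact set
$$\mathcal C_k(n)=\{\xi\in([0,n]\times K)^k:\ P_i(x_i)\le nM\text{ for every active }i\}.$$

**The amplitude $t$.** We define a quantity $\theta=\theta(t)$ and a set $I_k$ of admissible amplitudes.

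* If $N>4s$, define $c_1$ by $\int_{\mathbb R^N}U^2=c_1q^\beta$, and put $\theta=\frac12ac_1\beta(\kappa/k)^{\beta-1}t^{\beta-2}$. Let $I_k$ consist of the single $t$ with $\theta=1$.
* If $N=4s$, put $c_1=c_0^2|\mathbb S^{N-1}|/m$ and $\theta=ac_1\kappa k^{-1}\log(1/t)$. Let $I_k=\{t:|\theta-1|\le\delta\}$.

The number $\delta\in(0,\frac12]$ is fixed in Section 5, and no constant depends on it. In both cases $t\to0$ as $k\to\infty$, exponentially fast if $N=4s$.

**The functional.** Let $U_i$ be the bubble with centre $x_i$ and $q_i=t\rho_i$, with associated $\varepsilon_i,D_{il},Z_{il},Y_{il}$. For $\varphi\in X$ put
$$V_i=\Gamma(U_i^{p-1}),\quad W=\sum V_i,\quad\bar U=\sum U_i,\quad u=t\varphi-W,\quad v=u/t,$$
$$J(\varphi,\xi,t)=t^{-2}\big(E(u)-c^*\#\{\text{active }i\}\big)+\frac12\sum_{i,l}\Big(\int Y_{il}\varphi\Big)^2 .$$
The last term replaces the usual orthogonality conditions.

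In the estimates below, $k$ is large, $\xi\in\mathcal C_k(4)$, $t\in I_k$ and $\|\varphi\|_\infty\le L$. The constant $L$ is fixed in Section 5. Constants $C$ may depend on $L$, but not on $k,\xi,t,\varphi$. In this section $o(1)$ is uniform as $k\to\infty$.

We write $\partial$ for any derivative in the variables $(\varphi,(\log y_i),\log t)$ in a constant direction $(\psi,(h_i),\tau)$ with $\|\psi\|_X+\max|h_i|+|\tau|\le1$. The centres are held fixed, and $\tau=0$ if $N>4s$. The notation $F=O_n(\omega)$ means that $F$ and all such derivatives of order at most $n$ are bounded by $C\omega$. For Lipschitz functions, derivatives are taken almost everywhere along lines. We also write $\partial_i=y_i\,\partial/\partial y_i$.

Let $\Omega_j$ be the set of points of $\Omega$ whose nearest active centre is $x_j$.

**Lemma 5.**

(a) *$0\le V_i\le U_i\le q_i\Gamma_0(\cdot-x_i)$. Moreover $U_i=O_2(U_i)$, $V_i=O_2(V_i)$, $Y_{il}=O_2(U_i^{p-1})$ and $U_i-V_i=O_2(q_i)$.*

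(b) *On $\Omega$,*
$$U_i-V_i=q_i\gamma(\cdot,x_i)+O_2(q_i\varepsilon_i^s),\qquad V_i=q_i\Gamma(\cdot,x_i)+O_2(q_i\varepsilon_i^s|x-x_i|^{-2m-s}).$$

(c) *$\varepsilon_i+\varepsilon_i/d_{ij}\le Ct^{1/m}$, and $\sum_{i\ne j}q_i\Gamma_0(\cdot-x_i)\le Ct$ on $\Omega_j$.*

(d) *$\|U_i\|_{L^{3/2}(\Omega)}\le Cq_i$, $\ \int_\Omega U_i^\beta\le Cq_it$, and $\Gamma\bar U\le Ct$.*

(e) *$\Gamma_0*U_i^\beta\le C(1+|x-x_i|/\varepsilon_i)^{-m}$. On $\Omega$ this is at most $C\min\{1,U_i\}$.*

*Proof.* Parts (a) and (b) follow from (1), the positivity of $\Gamma$, and the explicit estimate
$$U_i-q_i\Gamma_0(\cdot-x_i)=O_2\big(q_i|x-x_i|^{-2m}\min\{1,\varepsilon_i^2|x-x_i|^{-2}\}\big).$$

For (c), note that $(\varepsilon_i/d_{ij})^{2m}\le Cq_itP_j(x_j)\le Ct^2$, and that $|x-x_i|\ge d_{ij}/2$ on $\Omega_j$.

The first bound in (d) follows from (a). Direct integration gives $\int_\Omega U_i^\beta\le Cq_i^\beta$ and $\Gamma U_i\le Cq_i^{\beta-1}$, with an extra factor $\log(1/q_i)$ if $N=4s$. By the choice of $I_k$, we have $q_i^{\beta-1}\le Ct$ if $N>4s$, and $q_i\log(1/q_i)\le Ct$ if $N=4s$. This gives the second bound and $\Gamma U_j\le Ct$. On $\Omega_j$ we also have $\sum_{i\ne j}\Gamma U_i\le Ct$, by (2) and (c).

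For (e), rescale to $\varepsilon_i=1$. Then $U^\beta\le C(1+|x|)^{-4s}\le C(1+|x|)^{-2s-m}$, and $2s<2s+m<N$. ∎

The leading part of $J$ is
$$\begin{aligned}\mathcal M={}&\frac12\|\varphi\|^2-\frac a2\int\varphi^2+a\sum_i\rho_i\Gamma\varphi(x_i)-\frac12\sum_{i\ne j}\rho_i\rho_j\Lambda(x_i,x_j)\\&-\frac{b-a}2\int(v^+)^2-\frac{\theta\kappa}{\beta k}\sum_iy_i^\beta .\end{aligned}$$

**Proposition 6.** *The remainder $R=J-\mathcal M$ satisfies $R=O_2(o(1))$ and $\partial_iR=o(1)\rho_i$. If $N=4s$, then also $t\partial_tR=O_1(t^{1/4})$.*

*Proof.* Put $e_i=u+U_i$ and $\mathcal R=\frac1p|u|^p-\sum_i(\frac1pU_i^p-U_i^{p-1}e_i)$. Expanding $\|u\|^2$ gives the identity
$$\begin{aligned}\tfrac12\|u\|^2-\tfrac1p\int|u|^p={}&c^*\#\{\text{active }i\}+\tfrac{t^2}2\|\varphi\|^2-\tfrac12\sum_{i\ne j}\int U_i^{p-1}V_j\\&+\tfrac12\sum_i\int U_i^{p-1}(U_i-V_i)-\int\mathcal R ,\end{aligned}$$
with integrals over $\mathbb R^N$.

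*The term $\mathcal R$.* Outside $\Omega$, $\mathcal R=(1-\frac1p)\sum U_i^p$, and the $i$-th term has integral $O_2(q_i^p)$. On $\Omega_j$ we have $e_j=O_2(t)$ and
$$\mathcal R=B(U_j,e_j)+\sum_{i\ne j}\big((1-\tfrac1p)U_i^p+U_i^{p-1}u\big),$$
where $B(U,e)=\frac1p|e-U|^p-\frac1pU^p+U^{p-1}e$. For $n=0,1,2$ we have $|\partial_e^nB|\le C|e|^{2-n}(U+|e|)^\beta$. Derivatives in $\log U$ are controlled by Euler's identity $U\partial_UB=pB-e\partial_eB$. Using $\sum_{i\ne j}U_i\le Ct$ and $\beta>1$, we obtain
$$\mathcal R=O_2\big(t^2(U_j+t)^\beta\big)\quad\text{on }\Omega_j .$$
By Lemma 5(d), $\int\mathcal R=O_2(t^{2+\beta})$.

For $j\ne i$, the same formulas give $|\partial_i\mathcal R|\le CtU_i(U_j+t)^\beta$ on $\Omega_j$. On $\Omega_i$ they give $|\partial_i\mathcal R|\le Ct^2U_i^\beta$ where $U_i\ge t$. Where $U_i\le t$, the definition of $\mathcal R$ gives $|\partial_i\mathcal R|\le Ct^{1+\beta}U_i$. By Lemma 5(a), (e),
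$$\sum_{j\ne i}\int_\Omega U_iU_j^\beta\le Cq_i\sum_{j\ne i}U_j(x_i)\le Cq_it .$$
Together with Lemma 5(d), this yields $|\partial_i\int\mathcal R|\le Ct^2q_i=Ct^3\rho_i$.

*Interactions.* Write $d=d_{ij}$ and $r=\sqrt{\varepsilon_id}$. On $B_r(x_i)$, Lemma 5(b) gives
$$V_j-q_j\Gamma(x_i,x_j)=O_2\big(q_jd^{-2m}(r/d+(\varepsilon_j/d)^s)\big).$$
Outside this ball, $U_i^{p-1}\le Cq_i\varepsilon_i^{2s}|x-x_i|^{-N-2s}$, and
$$\int_{|x-x_i|>r}|x-x_i|^{-N-2s}\big(d^{-2m}+|x-x_j|^{-2m}\big)dx\le Cr^{-2s}d^{-2m}.$$
Since $\int U_i^{p-1}=q_i$ and $s/(2m)>1/4$, Lemma 5(c) gives
$$\int U_i^{p-1}V_j=q_iq_j\Gamma(x_i,x_j)+O_2(t^{1/4}q_iq_jd_{ij}^{-2m}).$$
The same argument with $d=1$ gives
$$\int U_i^{p-1}(U_i-V_i)=q_i^2\gamma(x_i,x_i)+O_2(t^{1/4}q_i^2).$$

*The term $\int u^2$.* By Lemma 5(b) and (2), for $i\neq j$,
$$\int\varphi V_i=q_i\Gamma\varphi(x_i)+O_2(t^{1/4}q_i),\qquad\int V_iV_j=q_iq_j\Gamma_2(x_i,x_j)+O_2(t^{1/4}q_iq_jd_{ij}^{-2m}).$$
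Writing $V_i=U_i-(U_i-V_i)$ and integrating $U_i^2$ explicitly, we get
$$\int V_i^2=\begin{cases}c_1q_i^\beta+O_2(q_i^2),&N>4s,\\ c_1q_i^2\log(1/q_i)+q_i^2\chi(x_i)+O_2(t^{1/4}q_i^2),&N=4s,\end{cases}$$
for a bounded function $\chi$ on $K$.

*Conclusion.* The $i$-th penalty term in $J$ is $O_2(q_i^2)$, and the term with $v^+$ is kept exactly in $\mathcal M$. Now sum the estimates, using $\sum\rho_i\le C$ and $\sum_{j\ne i}\rho_jd_{ij}^{-2m}\le C$. We find $R=\sum_iR_i+R'$, where $R'=O_2(t^{1/4})$ and $|\partial_iR'|\le Ct^{1/4}\rho_i$. The term $R_i=O_2(\rho_i^2|\log\rho_i|)$ involves only the $i$-th bubble, and it does not depend on $t$ if $N=4s$. ∎

We record three consequences. On $\{v>0\}$ we have $W/t\le L$, so Lemma 5(a) gives $v^+=O_1(1)$. In a direction with $\tau=0$,
$$\begin{aligned}\partial\mathcal M={}&\langle\varphi,\psi\rangle-a\int\varphi\psi+a\sum_i\rho_i(\Gamma\psi+h_i\Gamma\varphi)(x_i)-\sum_{i\ne j}\rho_i\rho_jh_i\Lambda(x_i,x_j)\\&-(b-a)\int v^+\Big(\psi-\frac{\partial W}t\Big)-\frac{\theta\kappa}k\sum_ih_iy_i^\beta .\end{aligned}\tag{5}$$
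Here $\partial W/t=O_1(\bar U/t)$ and $\|\bar U/t\|_{L^{3/2}(\Omega)}\le C$. So in such a direction the increments of $\partial J$, denoted by $\Delta$, satisfy
$$|\Delta(\partial J)|\le C\big(\|\Delta\varphi\|+\max_i|\Delta\log y_i|+|\Delta\log t|\big)+o(1)\|\Delta\varphi\|_\infty . \tag{6}$$
Next, by Lemma 5(b),
$$\partial_iJ=\rho_i\Big[\Gamma\big(a\varphi+(b-a)v^+\big)(x_i)-\sum_{j\ne i}\rho_j\Lambda(x_i,x_j)-\theta y_i^{\beta-1}+o(1)\Big]=O(\rho_i). \tag{7}$$
Finally, the main term $\Gamma\rho$ of $W/t$ does not depend on $t$. Hence Lemma 5(b) gives
$$t\partial_tJ=\frac{ac_1\kappa^2}{2k^2}\sum_iy_i^2+O_1(t^{1/4})\qquad\text{if }N=4s. \tag{8}$$

## 4. The limit $k\to\infty$

Define the *defect* of a configuration by
$$\mathcal D(\xi)=\sum_{i\ne j}\rho_i\rho_j\Gamma(x_i,x_j)-2\int\Gamma\sigma\,d\rho+\|\Gamma\sigma\|^2+\frac1k\sum_{i=1}^k(y_i-1)^2 .$$
The interaction terms containing a given index $i$ add up to $O(\rho_i)$. So $\mathcal D$ is continuous on $\mathcal C_k(4)$, and changing one pair $(y_i,x_i)$ within $\mathcal C_k(4)$ changes $\mathcal D$ by $O(1/k)$.

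Consider a sequence $\xi\in\mathcal C_k(4)$ with $k\to\infty$. Along a subsequence, $\rho\rightharpoonup\rho_\infty$. Since $\sum\rho_i^2\to0$, also
$$\sum_{i\ne j}\rho_i\rho_j\delta_{(x_i,x_j)}\rightharpoonup\rho_\infty\otimes\rho_\infty .$$
By lower semicontinuity $\rho_\infty$ has finite energy, so $z=\Gamma\rho_\infty\in H$. Along a further subsequence there are $d,d'\ge0$ with
$$\sum_{i\ne j}\rho_i\rho_j\Gamma(x_i,x_j)\to\|z\|^2+d,\quad\frac1k\sum_{i=1}^k(y_i-1)^2\to d',\quad\mathcal D\to\|z-\Gamma\sigma\|^2+d+d'. \tag{9}$$
By Lemma 5(b), $W/t\to z$ in $L^1$.

Call the sequence *good* if $\mathcal D\to0$. By (9), it is enough that $\limsup\mathcal D\le0$. For a good sequence $\rho_\infty=\sigma$ and $d=d'=0$. The equality $d=0$ says that $\Gamma$ is uniformly integrable with respect to the measures above. Since $\Lambda\le C(\Gamma+1)$ on $K\times K$, it follows that
$$\sum_{i\ne j}\rho_i\rho_j(F\Lambda)(x_i,x_j)\to\iint F\Lambda\,\sigma\otimes\sigma\qquad\text{for all }F\in C(K\times K). \tag{10}$$
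By (4), the sequence $\xi^0$ is good.

A limit proved along all good sequences holds uniformly on any family of configurations on which $\mathcal D\to0$ uniformly. We use this without further comment. Put $J^*=\kappa(\frac12-\frac1\beta)$.

**Lemma 7.** *Along a good sequence, $\mathcal M(\varphi_0,\xi,t)=J^*+\frac\kappa\beta(1-\theta)+o(1)$. Conversely, if $\theta\to1$ and $\liminf\mathcal M(\varphi_0,\xi,t)\ge J^*$, then the sequence is good.*

*Proof.* Pass to a subsequence as in (9). Since $0\le v^+\le\varphi_0$, we have $v^+\to(\varphi_0-z)^+$ in $L^2$. Testing the equation for $w$ with $w$ gives $\|w\|^2-b\int w^2=-\kappa$. Hence
$$\tfrac12\|\varphi_0\|^2-\tfrac12\|\Gamma\sigma\|^2-\tfrac b2\int w^2=\tfrac\kappa2 .$$
Together with (10), this proves the first claim.

For the converse, use the lower semicontinuity of $\Gamma_2$ and the inequality $y^\beta/\beta\ge1/\beta+(y-1)+c(y-1)^2$ on $[0,4]$. They give
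$$\limsup\mathcal M\le\tfrac12\|\varphi_0\|^2-\tfrac12\|z\|^2-\tfrac d2-\int G(\varphi_0-z)-\tfrac\kappa\beta+\kappa-\rho_\infty(K)-c\kappa d'.$$
Put $\omega=z-\Gamma\sigma$. By convexity, $G(\varphi_0-z)=G(w-\omega)\ge\frac b2w^2-bw\omega$. Also
$$\|z\|^2=\|\Gamma\sigma\|^2+2\int\sigma\omega+\|\omega\|^2,\qquad\int(bw-\sigma)\omega=\int w\,d\rho_\infty-\kappa\le\rho_\infty(K)-\kappa .$$
Therefore $\limsup\mathcal M\le J^*-\frac12\|\omega\|^2-\frac d2-c\kappa d'$. This forces $\omega=0$ and $d=d'=0$. ∎

We now couple the bubble sizes to $\varphi$. For $\xi\in\mathcal C_k(2)$, let $\xi^\varphi$ have the same centres and the weights
$$y_i^\varphi=y_i\exp\big(T(\varphi-\varphi_0)(x_i)\big).$$
If $\|\varphi-\varphi_0\|$ is small, then $\frac12y_i\le y_i^\varphi\le2y_i$, so $\xi^\varphi\in\mathcal C_k(4)$. Put
$$\hat J(\varphi)=J(\varphi,\xi^\varphi,t),\qquad\hat{\mathcal M}(\varphi)=\mathcal M(\varphi,\xi^\varphi,t),\qquad\eta(\xi,t)=\|\hat{\mathcal M}'(\varphi_0)\|_{H^*}.$$

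**Lemma 8.**

(a) *Along a good sequence, $\eta\le C|\theta-1|+o(1)$.*

(b) *Given $L$, there are $c,r>0$ with the following property. Suppose $1/k$, $\mathcal D(\xi)$ and $|\theta-1|$ are at most $r$. Then*
$$\big(\hat{\mathcal M}'(\varphi_1)-\hat{\mathcal M}'(\varphi_2)\big)[\varphi_1-\varphi_2]\ge c\|\varphi_1-\varphi_2\|^2$$
*for all $\varphi_1,\varphi_2$ in the convex set*
$$\mathcal O=\{\varphi\in\varphi_0+(X\cap H_0):\ \|\varphi-\varphi_0\|\le r,\ \|\varphi\|_\infty\le L\}.$$

*Proof.* Take a good sequence, functions $\varphi\to\varphi_0$ in $H$ with $\|\varphi\|_\infty\le L$, and directions $\psi\in X$ with $\|\psi\|=1$. Put $h=T\psi$ and $h_i=h(x_i)$. Along a subsequence, $\psi\to\psi_\infty$ weakly in $H$ and strongly in $L^3$, and $h\to h_\infty=T\psi_\infty$ uniformly.

Below, $y_i,\rho_i,W$ refer to $\xi^\varphi$, and dots denote derivatives in the direction $\psi$. By Lemma 5(b),
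$$W/t\to\Gamma\sigma,\qquad\dot W/t\to\Gamma(h_\infty\sigma),\qquad\ddot W/t\to\Gamma(h_\infty^2\sigma)\qquad\text{in }L^1 .$$
These three functions are uniformly bounded on $\{v>0\}$, and $v\to w>0$ in measure.

For (a), take $\varphi=\varphi_0$ and pass to the limit in (5), using (3) and (10). The terms without $h$ tend to $\langle\varphi_0,\psi_\infty\rangle-b\int w\psi_\infty=0$. The remaining terms equal
$$\int h_\infty(w-\theta)\sigma+o(1)=(1-\theta)\int h_\infty\sigma+o(1).$$

For (b), note that $\hat{\mathcal M}$ is $C^{1,1}$ along lines. Its second derivative is, almost everywhere,
$$\begin{aligned}&\|\psi\|^2-a\int\psi^2+a\sum_i\rho_i(2h_i\Gamma\psi+h_i^2\Gamma\varphi)(x_i)-\frac12\sum_{i\ne j}\rho_i\rho_j(h_i+h_j)^2\Lambda(x_i,x_j)\\&\qquad-(b-a)\int_{\{v>0\}}\Big[\Big(\psi-\frac{\dot W}t\Big)^2-v\frac{\ddot W}t\Big]-\frac{\theta\kappa\beta}k\sum_ih_i^2y_i^\beta .\end{aligned}$$
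Suppose $\theta\to1$ and $\psi\in H_0$. In the limit, the terms containing $h_\infty^2$ add up to
$$\int h_\infty^2(\Theta-\Lambda\sigma-\beta)\sigma=-(\beta-1)\int h_\infty^2\sigma .$$
So the whole expression tends to $1-\|\psi_\infty\|^2+\mathcal Q(\psi_\infty,T\psi_\infty)$. By Lemma 4, this is at least a fixed constant $2c>0$. If (b) failed with this $c$ for $r=1/n$ and all large $n$, we would obtain a sequence contradicting this limit. ∎

## 5. Reduction to finite dimensions

Put
$$\mathcal L_i\psi=(p-1)U_i^\beta\psi-\sum_lY_{il}\int Y_{il}\psi,\qquad\mathcal K\psi=\sum_i\Gamma(\mathcal L_i\psi).$$
Since $q_iU_i\le C$, we have $|\mathcal L_i\psi|\le CU_i^\beta\|\psi\|_\infty$.

**Lemma 9.** *For large $k$ and all $\psi\in L^\infty(\Omega)$, we have $\|\psi\|_\infty\le C_0\|\psi-\mathcal K\psi\|_\infty$, with $C_0$ independent of $L$.*

*Proof.* First consider a single bubble and the operator $\mathcal K^0\psi=\Gamma_0*\mathcal L\psi$ on $L^\infty(\mathbb R^N)$. It is compact, because the image of the unit ball is equicontinuous and decays uniformly by Lemma 5(e).

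Suppose $\psi=\mathcal K^0\psi$. Multiplying by $Y_l$ and integrating gives $\int Y_l\psi=(1-n_l)\int Y_l\psi$, so $\int Y_l\psi=0$. Since $N<6s$, we have $U^\beta\in L^{p'}(\mathbb R^N)$, and hence $\psi\in\dot H^s$. Nondegeneracy now gives $\psi=0$. Thus $1-\mathcal K^0$ is invertible. By scaling, the norm of its inverse does not depend on the bubble.

Now let $\|\psi\|_\infty=1$, extend $\psi$ by zero, and put $\psi_j=\psi1_{\Omega_j}$. By Lemma 5(c), $\Omega_j$ contains the ball $B_j$ with centre $x_j$ and radius $ct^{-1/m}\varepsilon_j$. Off $\Omega_j$ we have $\psi_j=0$, and $\mathcal K_j^0\psi_j=o(1)$ by Lemma 5(e). On $\Omega_j$ we have three estimates:

* $\sum_{i\ne j}|\Gamma\mathcal L_i\psi|\le Ct$, by Lemma 5(c), (e);
* $\Gamma\mathcal L_j\psi-\mathcal K_j^0\psi=o(1)$, by (1) and Lemma 5(e);
* $\mathcal K_j^0(\psi-\psi_j)=o(1)$, by scaling, since $\psi-\psi_j$ vanishes on $B_j$.

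Hence $\|\psi_j\|_\infty\le C\|\psi_j-\mathcal K_j^0\psi_j\|_\infty\le C\|\psi-\mathcal K\psi\|_\infty+o(1)$. Take the maximum over $j$. ∎

Let $\Psi(\varphi)$ be the orthogonal projection onto $H_0$ of the $H$-gradient of $\hat J$. With all bubbles taken from $\xi^\varphi$, and with $\zeta_0=\varphi_0$,
$$\Psi(\varphi)=\varphi-\Gamma\mathcal F+\sum_{\alpha\ge0}\ell_\alpha\zeta_\alpha, \tag{11}$$
$$\mathcal F=t^{-1}\Big(|u|^\beta u+\sum_iU_i^{p-1}\Big)+G'(v)-\sum_{i,l}Y_{il}\int Y_{il}\varphi .$$
Here $\ell_\alpha=\sum_ig_\alpha(x_i)\partial_iJ$ for $\alpha\ge1$. Also $\ell_0=-\hat J'(\varphi)[\varphi_0]/\|\varphi_0\|^2$ if $N=4s$, and $\ell_0=0$ otherwise. Each $\ell_\alpha$ is a bounded multiple of a derivative to which (5) and (6) apply.

On $\Omega_j$ we have $|u|^\beta u+U_j^{p-1}=\partial_eB(U_j,e_j)$. Therefore
$$\mathcal F=O_1\Big(1+\sum_iU_i^\beta+\bar U/t\Big),\qquad\Gamma\mathcal F=O_1(1), \tag{12}$$
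where the second estimate uses Lemma 5(c)–(e). In particular $\|\Psi(\varphi_0)\|_\infty\le C_1$, and $C_1$ is independent of $L$ because only $\varphi_0$ is involved.

We now fix $L=\|\varphi_0\|_\infty+2C_0C_1+2$, and then $r$ and $\mathcal O$ as in Lemma 8. Let
$$\mathcal A_k=\{\xi\in\mathcal C_k(2):\mathcal D(\xi)\le\delta\}.$$

**Proposition 10.** *Let $\delta$ be small and $k$ large. For each $(\xi,t)\in\mathcal A_k\times I_k$, the map $\Psi$ has a unique zero $\varphi=\varphi(\xi,t)$ in $\mathcal O$. This zero and the value $f(\xi,t)=\hat J(\varphi(\xi,t))$ satisfy*
$$\|\varphi-\varphi_0\|\le C\eta+o(1),\qquad-C\eta^2-o(1)\le f(\xi,t)-\mathcal M(\varphi_0,\xi,t)\le o(1). \tag{13}$$
*The function $f$ is continuous. As long as the set of active indices does not change, $f$ is $C^1$, and its derivatives are the partial derivatives of $\hat J$ with $\varphi$ held fixed.*

*Proof.* *Stability.* Let $\varphi_1,\varphi_2\in\mathcal O$ and $\psi=\varphi_1-\varphi_2$. On $\Omega_j$,
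$$\Big||u|^\beta-\sum_iU_i^\beta\Big|\le Ct(U_j+t)^{\beta-1}\le Ct(1+\bar U).$$
So, with the bubbles held fixed, the increment of $\Gamma\mathcal F$ is $\mathcal K\psi+O(t\|\psi\|_\infty+\|\psi\|)$ in $L^\infty$. The logarithms of the weights change by $O(\|\psi\|)$. The effect of this change, and of a change in $t$, is controlled by (12). The coefficients $\ell_\alpha$ are controlled by (6). Lemma 9 now gives
$$\|\psi\|_\infty\le2C_0\|\Psi(\varphi_1,t_1)-\Psi(\varphi_2,t_2)\|_\infty+C\|\psi\|+C|\log(t_1/t_2)|. \tag{14}$$
For fixed $t$, Lemma 8(b) and Proposition 6 give
$$\langle\Psi(\varphi_1)-\Psi(\varphi_2),\psi\rangle\ge c\|\psi\|^2-o(1)\|\psi\|_X^2 . \tag{15}$$
Combining (14) and (15), we obtain
$$\|\varphi_1-\varphi_2\|_X\le C\|\Psi(\varphi_1)-\Psi(\varphi_2)\|_X . \tag{16}$$

*Existence.* Suppose $\varphi\in\mathcal O$ and $\Psi(\varphi)=\lambda\Psi(\varphi_0)$ with $0\le\lambda\le1$. By (15) and Proposition 6,
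$$c\|\varphi-\varphi_0\|^2\le\eta\|\varphi-\varphi_0\|+o(1).$$
This gives the first estimate in (13). By Lemma 8(a), $\eta$ is as small as we wish if $\delta$ is small and $k$ is large. Then $\|\varphi-\varphi_0\|<r$, and (14) gives $\|\varphi-\varphi_0\|_\infty\le2C_0C_1+1$. So $\varphi$ lies in the relative interior of $\mathcal O$.

For fixed parameters, $\psi\mapsto\Psi(\varphi_0+\psi)$ is a compact perturbation of the identity of $X\cap H_0$, and it is injective by (16). By Schauder's invariance of domain theorem, it is open on the interior of its domain. So the set of $\lambda\in[0,1]$ with $\lambda\Psi(\varphi_0)\in\Psi(\mathcal O)$ is relatively open. It is closed by (16), and it contains $1$. Hence it contains $0$.

At the zero of $\Psi$, Proposition 6 gives $\hat{\mathcal M}'(\varphi)[\varphi-\varphi_0]=o(1)$. By convexity,
$$\hat{\mathcal M}(\varphi_0)-\eta\|\varphi-\varphi_0\|\le\hat{\mathcal M}(\varphi)\le\hat{\mathcal M}(\varphi_0)+o(1).$$
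This completes the proof of (13).

*Differentiability.* Fix $k$ and the set of active indices. Then $\Psi$ is locally Lipschitz in $(\xi,t)$, and by (16) so is $\varphi(\xi,t)$. Since $\hat J$ is $C^1$ and $\hat J'(\varphi)$ vanishes on $H_0$, the assertion about derivatives follows.

*Continuity when weights tend to zero.* Fix $k$ and let $(\xi^n,t^n)\to(\xi,t)$. Along a subsequence, the corresponding zeros $\varphi^n$ converge weakly in $H$ and almost everywhere to some $\varphi\in\mathcal O$.

If $y_i^n\to0$, then $U_i+U_i^\beta\to0$ in $L^{p'}(\Omega)$, and $\partial_iJ\to0$ by (7). So $\mathcal F$ converges in $L^{p'}$, by (12) and dominated convergence. The remaining derivatives in the $\ell_\alpha$ converge by the weak continuity of $E'$. By (11), $\varphi^n\to\varphi$ strongly in $H$ and $\Psi(\varphi)=0$. Thus $\varphi=\varphi(\xi,t)$.

With all other variables fixed, $J$ is continuous at $y_i=0$. Indeed, for fixed $u'\in H$ the Brezis–Lieb lemma gives $E(u'-V_i)\to E(u')+c^*$ as $q_i\to0$. Also $|\partial J/\partial y_i|\le C$ by (7). So we may replace the vanishing weights by zero at a cost tending to zero, and $f(\xi^n,t^n)\to f(\xi,t)$ follows. ∎

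By (13) and Lemmas 7 and 8(a), along a good sequence we have, uniformly for $t\in I_k$,
$$f(\xi,t)=J^*+\frac\kappa\beta(1-\theta)+O\big((1-\theta)^2\big)+o(1). \tag{17}$$
Fix $\delta$ so small that Proposition 10 holds and the quadratic term in (17) is at most $\frac\kappa4|1-\theta|$ in absolute value.

## 6. Proof of Theorem 1

Define
$$\Phi(\xi)=\min_{t\in I_k}t^2f(\xi,t),$$
and call a minimizing $t$ *optimal* for $\xi$. Let $\xi^*$ maximize the continuous function $\Phi$ on the compact set $\mathcal A_k$, which contains $\xi^0$. If $\xi'\in\mathcal A_k$ and $t'$ is optimal for $\xi'$, then $t'^2f(\xi^*,t')\ge\Phi(\xi^*)\ge\Phi(\xi')$. Hence
$$f(\xi^*,t')\ge f(\xi',t'). \tag{18}$$

**Step 1. Along a good sequence, optimal amplitudes satisfy $\theta\to1$.**

Only $N=4s$ needs an argument. In this case $J^*=0$ and $t=t(\theta)=e^{-ck\theta}$. Fix $0<\epsilon<\delta$. For large $k$, (17) gives:

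* $f>0$ for $\theta\le1-\epsilon$;
* $t^2f\le-c'\epsilon\,t(1+\epsilon/2)^2$ at $\theta=1+\epsilon/2$, with $c'>0$;
* $|t^2f|\le Ct(1+\epsilon)^2=o\big(t(1+\epsilon/2)^2\big)$ for $\theta\ge1+\epsilon$.

So every optimal amplitude has $|\theta-1|<\epsilon$.

**Step 2. The sequence $\xi^*$ is good.**

Let $t'$ be optimal for $\xi^0$. Then $\theta(t')\to1$ by Step 1. By (13), (18) and (17),
$$\mathcal M(\varphi_0,\xi^*,t')\ge f(\xi^*,t')-o(1)\ge f(\xi^0,t')-o(1)=J^*-o(1).$$
Now apply Lemma 7.

**Step 3. The contribution of one bubble.**

Consider a good sequence $\xi\in\mathcal A_k$ and amplitudes with $\theta\to1$. By (13), $\varphi\to\varphi_0$ in $H$. Hence $y_i^\varphi/y_i\to1$ uniformly, and $v^+\to w$ in $L^3$. Put
$$w_i(x)=\Theta(x)-\sum_{j\ne i}\rho_j\Lambda(x,x_j).$$
By (7) and (3), uniformly over active $i$,
$$\frac{\partial f}{\partial y_i}=\frac\kappa k\big[w_i(x_i)-y_i^{\beta-1}+o(1)\big].$$
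Decreasing $y_i$ keeps the configuration in $\mathcal C_k(2)$ and changes $\mathcal D$ by $O(1/k)$. So we may integrate. If $\xi^{(i)}$ denotes $\xi$ with $y_i$ replaced by $0$, then
$$f(\xi,t)-f(\xi^{(i)},t)=\frac\kappa k\Big[y_iw_i(x_i)-\frac{y_i^\beta}\beta+o(1)\,y_i\Big]. \tag{19}$$

The functions $w_i$ have three properties, uniformly in $i$:
$$w_i\le M-2-P_i\ \text{ on }K,\qquad w_i\le w+o(1)\ \text{ on }K,\qquad w_i\to w\ \text{ in }L^1 . \tag{20}$$
The first follows from $\Lambda\ge\Gamma_0-\gamma$ and the choice of $M$. The other two use $\rho\rightharpoonup\sigma$ and $\Theta=w+\Lambda\sigma$. The second then follows from the lower semicontinuity of $\Lambda$ and the continuity of $\Lambda\sigma$. The third follows from the convergence of Green potentials.

**Step 4. The maximizer is an interior point.**

Write $\xi^*=(y_i,x_i)$. Suppose $P_i(x_i)>M$ for some active $i$. Then $w_i(x_i)<-2$ by (20). Let $t'$ be optimal for the configuration with this bubble removed. By Step 1 and (19), the removal strictly increases $f(\cdot,t')$. This contradicts (18). Hence
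$$P_i(x_i)\le M\quad\text{for all active }i. \tag{21}$$

Now fix any index $i$, active or not, and let $r_k=k^{-1/(N-s)}$. The balls $B_{r_k}(x_j)$ have total volume $o(1)$, whereas $\{w=1\}$ has positive measure. By the third property in (20), there is a point $x'\in\{w=1\}$ outside these balls with $w_i(x')\ge1-o(1)$.

Let $\xi'$ be obtained from $\xi^*$ by replacing $(y_i,x_i)$ with $(1,x')$. By (20), $P_i(x')\le M$. The other potentials $P_j(x_j)$ increase by at most $Ck^{-1}r_k^{-2m}=o(1)$. By (21), $\xi'\in\mathcal C_k(2)$. The sequence $\xi'$ is good, so $\xi'\in\mathcal A_k$.

Apply (19) to $\xi^*$ and to $\xi'$, at an amplitude that is optimal for $\xi'$. Then (18) and the second property in (20) give
$$y_iw(x_i)-\frac{y_i^\beta}\beta\ge1-\frac1\beta-o(1).$$
We have $w\le1$, and $y-y^\beta/\beta$ has its unique maximum at $y=1$ because $\beta>1$. Therefore
$$y_i\to1,\qquad w(x_i)\to1,\qquad\text{uniformly in }1\le i\le k .$$
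Together with (21) and $\mathcal D(\xi^*)\to0$, this shows that all $k$ indices are active and that $\xi^*$ is an interior point of $\mathcal A_k\subset\mathbb R^{k(N+1)}$.

**Step 5. The optimal amplitude for $\xi^*$ is unique.**

Again only $N=4s$ needs an argument. Regard $f$ and $\varphi$ as functions of $\tau=\log t$, and let $\psi=\varphi(\tau_1)-\varphi(\tau_2)$. By (14),
$$\|\psi\|_X\le C(\|\psi\|+|\tau_1-\tau_2|).$$
By (8), the mixed derivative of $\hat J$ in $\tau$ and in the direction $\psi$ is $O(1/k)\|\psi\|_X$. So (15) gives
$$c\|\psi\|^2\le o(1)\|\psi\|_X^2+O(1/k)\,|\tau_1-\tau_2|\,\|\psi\|_X .$$
It follows that $\|\psi\|=o(1)|\tau_1-\tau_2|$ and $\|\psi\|_X\le C|\tau_1-\tau_2|$.

By (8) again,
$$f'(\tau)=\frac{ac_1\kappa^2}{2k^2}\sum_i(y_i^\varphi)^2+O_1(t^{1/4}).$$
Here $t^{1/4}=o(1/k)$, and $\log y_i^\varphi$ is Lipschitz in $\varphi$ for the $H$-norm. Thus $f'\ge c/k$, while $f'$ has Lipschitz constant $o(1/k)$. So $2f+f'$ is strictly increasing, and $e^{2\tau}f$ has at most one critical point. By Step 1, every optimal amplitude is interior to $I_k$. Hence the optimal amplitude is unique.

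**Step 6. The solution.**

Let $t$ be optimal for $\xi^*$, and let $\varphi=\varphi(\xi^*,t)$. Since $f$ is $C^1$ and the minimizing $t$ is unique, $\Phi$ is differentiable at $\xi^*$ with gradient $t^2\nabla_\xi f$. By Step 4, this gradient vanishes.

Introduce the independent variables $\phi=t\varphi$, $q=(q_i)$ and $x=(x_i)$, and write
$$\mathcal E(\phi,q,x)=E(\phi-W)+\frac12\sum_{i,l}\Big(\int Y_{il}\phi\Big)^2=kc^*+t^2J .$$
We evaluate at the point corresponding to $(\varphi,(\xi^*)^\varphi,t)$.

* The equations $\partial f/\partial y_i=0$ give $\nabla_q\mathcal E=0$.
* The equations $\nabla_{x_i}f=0$ then give $\nabla_x\mathcal E=0$.
* The equation $\Psi(\varphi)=0$ then shows that $\partial_\phi\mathcal E$ vanishes on $H_0$.
* If $N=4s$, the equation $\partial_t(t^2f)=0$ gives $\partial_\phi\mathcal E[\varphi]=0$, and $\varphi\notin H_0$.

So in both cases we are at a critical point of $\mathcal E$.

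Put $c_{il}=\int Y_{il}\varphi$. The equation $\partial_\phi\mathcal E=0$ reads $E'(u)=-t\sum c_{jl}Y_{jl}$ in $H^*$. Substituting this into $D_{il}\mathcal E=0$ gives
$$\sum_{j,l'}c_{jl'}\int Y_{jl'}\,D_{il}V_i+t\sum_{l'}c_{il'}\int\varphi\,D_{il}Y_{il'}=0 .$$
By (1), $D_{il}V_i=Z_{il}+O(q_i)$ and $|D_{il}V_i|\le CU_i$. Moreover
$$\int|D_{il}Y_{il'}|\le Cq_i,\qquad\sum_{j\ne i}\int U_j^{p-1}U_i\le q_i\sum_{j\ne i}U_j(x_i)\le Cq_it .$$
Hence $n_l|c_{il}|\le o(1)\max_{j,l'}|c_{jl'}|$ for all $i$ and $l$, and all $c_{il}$ vanish.

Therefore $u_k=t\varphi-W$ is a bounded solution of (P), and
$$E(u_k)=kc^*+t^2f(\xi^*,t)=kc^*+o(1).$$
It changes sign, because $u_k/t\to w>0$ in $L^1$, while $u_k\le Ct-U_i<0$ near each $x_i$. ∎
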